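# A critical cutoff for enhanced binding and mass renormalization in non-relativistic QED

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a spinless particle coupled to the quantized radiation field, with a small fine structure constant $\alpha$ and a large ultraviolet cutoff $\Lambda$. We prove that there is a sharp self-trapping transition at $\Lambda=\kappa_c\alpha^{-5/2}$, where $\kappa_c$ is given by an explicit variational problem. Below this cutoff, the effective mass, the binding energy and the binding threshold converge to their Schrödinger values as $\alpha\to0$. For $\Lambda=\kappa\alpha^{-5/2}$ with any $\kappa>\kappa_c$, the effective mass diverges, arbitrarily weak potentials bind, and the binding energy converges to the full depth of the well.

## 1. Introduction.

A charged particle is bound more easily when it interacts with the photon field. Chen, Vougalter and Vugalter [CVV] showed that the binding energy strictly increases and the binding threshold strictly decreases, provided that the self-energy is an eigenvalue at total momentum zero. For a spinless particle both effects are now known for all $\alpha$ and $\Lambda$ [KM, HaS]. These results do not tell us how large the effects are. In nature $\alpha$ is small, while $\Lambda$ is an artificial parameter which one would like to take large. This leads to two questions:

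1. For small $\alpha$, up to which cutoff is the dressed particle still a small perturbation of a Schrödinger particle?
2. What happens when this cutoff is exceeded?

Perturbation theory suggests a gradual change near $\Lambda\sim\alpha^{-4}$, because the first two corrections to the mass are of order $\alpha\log\Lambda$ and $\alpha^2\sqrt\Lambda$ [HS2]. We show that the change is abrupt, and that it occurs much earlier, while these corrections still tend to zero.

The mechanism is as follows. A localized particle can lower the term $\alpha A^2$ by squeezing the vacuum fluctuations around it. Above a critical cutoff the gain exceeds the cost of localization. The particle then sits in a cloud of squeezed modes, which it must carry along. A similar jump has long been predicted by variational calculations for the acoustic polaron [ST].

Let us describe what was known. Enhanced binding was first established in [HS1, HVV]. At *fixed* cutoff, the binding threshold and the effective mass tend to their bare values as $\alpha\to0$ [BV, BCFS]. Lieb and Loss [LL] introduced the squeezed trial states just described; see also [BH]. They noticed that perturbation theory for the self-energy cannot hold beyond the scale $\Lambda\sim\alpha^{-5/2}$. Recently Futakuchi found the leading asymptotics of the self-energy for $\alpha^{5/2}\Lambda\to\infty$, leaving the region $\alpha^{5/2}\Lambda\sim1$ open [F1]. He also proved that the effective mass grows faster than $\Lambda$ at fixed $\alpha$ [F2]. To our knowledge, it was not known that the particle stays light up to the Lieb–Loss scale, nor that there is a sharp transition there.

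The hardest part is the light phase. The self-energy can be of order $\alpha^{-4}$, and several orders of its expansion diverge, whereas we need energy differences up to $o(1)$. We do not expand the self-energy. Instead, we show that a Hardy-type inequality for the renormalized Hamiltonian, valid up to an error $\lambda$, makes the past and the future of the particle path nearly independent. This implies the same inequality with a much smaller error. Finitely many repetitions reduce the error to order one.

## 2. Definitions and main theorems.

We use the units of [CVV], in which $\hbar=c=1$ and the bare mass is $1/2$. On $L^2(\mathbb R^3)\otimes\mathcal F$ let
$$H=T+V(x),\qquad T=(p+\sqrt\alpha A(x))^2+H_f,$$
$$A(x)=\sum_{\lambda=1,2}\int_{|k|\le\Lambda}\frac{\varepsilon_\lambda(k)}{2\pi|k|^{1/2}}\big[a_\lambda(k)e^{ikx}+a^*_\lambda(k)e^{-ikx}\big]dk .$$
Here $\mathcal F$ is the photon Fock space, with vacuum $\Omega$, number operator $N$, energy $H_f=d\Gamma(|k|)$ and momentum $P_f=d\Gamma(k)$. The potential $V\in L^2_{loc}(\mathbb R^3)$ is real, independent of $\alpha$, and tends to zero at infinity.

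The operator $T$ commutes with $P_{tot}=p+P_f$. We denote its fibres by $T_P$ and put
$$E(P)=\inf\operatorname{spec}T_P,\qquad E_0=\inf\operatorname{spec}T=E(0)\le\alpha\Lambda^2/\pi .$$
By the effective mass $m_{\rm eff}$ we mean any limit point of $P^2/\big(2(E(P)-E_0)\big)$ as $P\to0$. The binding energies with and without the field are
$$\Delta_E=E_0-\inf\operatorname{spec}H,\qquad e_0=-\inf\operatorname{spec}(p^2+V).$$

When we discuss thresholds, $V=\beta V_0$, where in addition $V_0\in L^{3/2}$ and the negative part of $V_0$ is nontrivial. We set
$$\beta_0=\sup\{\beta\ge0:e_0=0\},\qquad\beta_1=\sup\{\beta\ge0:\Delta_E=0\}.$$
By [GLL], $H$ has a ground state when $\beta>\beta_1$.

For $t\ge0$ define
$$G(t)=\int_{|k|\le1}\frac{(8\pi t)^2}{2|k|\big(\sqrt{k^2+8\pi t}+|k|\big)^2}\,\frac{dk}{(2\pi)^3}.$$
With $\phi$ ranging over the real functions in $H^1(\mathbb R^3)$ with $\|\phi\|_2=1$, put
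$$\kappa_c^{2/3}=\inf_\phi\frac{\|\nabla\phi\|^2}{\int G(\phi^2)\,dx},\qquad \Xi(\kappa)=\sup_\phi\Big\{\int G(\phi^2)\,dx-\kappa^{-2/3}\|\nabla\phi\|^2\Big\}. \tag{2.1}$$
Since $0<G(t)\le Ct^{5/3}$ for $t>0$, the Gagliardo–Nirenberg inequality gives $0<\kappa_c<\infty$.

**Theorem 1.** (The self-energy) *Let $\Lambda=\kappa\alpha^{-5/2}$ with $\kappa>0$ fixed. Then*
$$\lim_{\alpha\to0}\frac{E_0}{\alpha\Lambda^2}=\frac1\pi-\Xi(\kappa).$$
*We have $\Xi(\kappa)=0$ for $\kappa\le\kappa_c$, and $\Xi(\kappa)\ge c\,(\kappa_c^{-2/3}-\kappa^{-2/3})$ with some $c>0$ for $\kappa>\kappa_c$. In particular, the limit is not differentiable at $\kappa_c$.*

**Theorem 2.** (Below the critical cutoff) *Fix $\bar\kappa<\kappa_c$. As $\alpha\to0$, the following hold uniformly in $0<\Lambda\le\bar\kappa\alpha^{-5/2}$:*

*i) $T-E_0\to p^2+H_f$ in the norm resolvent sense;*

*ii) $(E(P)-E_0)/P^2\to1$ uniformly in $0<|P|\le1/2$, and in particular $m_{\rm eff}\to1/2$;*

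*iii) $\Delta_E\to e_0$ and $\beta_1\to\beta_0$.*

**Theorem 3.** (Above the critical cutoff) *Let $\Lambda=\kappa\alpha^{-5/2}$ with $\kappa>\kappa_c$ fixed. As $\alpha\to0$:*

*i) $(E(P)-E_0)/P^2\to0$ uniformly in $P\ne0$, and in particular $m_{\rm eff}\to\infty$;*

*ii) $\Delta_E\to-\operatorname{ess\,inf}V\in[0,\infty]$ and $\beta_1\to0$.*

*Remarks.* 1. The transition is sharp in the limit $\alpha\to0$. We do not claim a singularity at a fixed positive $\alpha$.

2. We do not treat particles with spin, because the proofs use positivity of a path measure. We also do not determine the mass at $\kappa=\kappa_c$.

**Corollary.** *Fix $V_0$ and $0<\varepsilon<1$, and put $\Lambda_c=\kappa_c\alpha^{-5/2}$. For every sufficiently small $\alpha$:*

*i) $m_{\rm eff}\le\frac12+\varepsilon$ and $\beta_1\ge\beta_0-\varepsilon$ for all $\Lambda\le(1-\varepsilon)\Lambda_c$;*

*ii) $m_{\rm eff}\ge1/\varepsilon$ and $\beta_1\le\varepsilon$ for $\Lambda=(1+\varepsilon)\Lambda_c$.*

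In the proofs $\alpha$ is small, and constants do not depend on $\alpha$. For $U\ge0$ we use the Kato norm
$$\|U\|_K=\sup_z\int\frac{U(x)\,dx}{4\pi|x-z|}.$$
It satisfies $U\le\|U\|_K\,p^2$. Conjugating with $e^{ixP_f}$ also gives $U\le\|U\|_KP_{tot}^2$. The Feynman–Kac formula and three of its consequences, (A1)–(A3), are collected in the Appendix.

## 3. Proof of Theorem 1.

Put $\kappa=\alpha^{5/2}\Lambda$ and $\ell=\alpha^{-1/2}$. Measuring lengths in units of $\alpha^{5/2}$ transforms $\alpha^4T$ into
$$\tilde T=(\ell p+A(x))^2+\ell^{-3}H_f ,$$
where $A$ now has cutoff $\kappa$. Define
$$F_\kappa(t)=\int_{|k|\le\kappa}\big(\sqrt{k^2+8\pi t}-|k|\big)\frac{dk}{(2\pi)^3}=\frac{\kappa^2t}\pi-\kappa^4G(t/\kappa^2).$$
Replacing $\phi(x)$ by $\kappa\phi(\kappa^{2/3}x)$, we obtain from (2.1), for normalized $\phi$,
$$e(\kappa):=\inf_\phi\Big\{\|\nabla\phi\|^2+\int F_\kappa(\phi^2)\Big\}=\kappa^2\Big(\frac1\pi-\Xi(\kappa)\Big), \tag{3.1}$$
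$$\kappa^4\int G(\phi^2/\kappa^2)\le(\kappa/\kappa_c)^{2/3}\|\nabla\phi\|^2 . \tag{3.2}$$
We have to show that $\inf\operatorname{spec}\tilde T\to e(\kappa)$.

Let $w=\ell^{-1/n_0}$, where $n_0$ is a sufficiently large absolute constant. The lower bounds below are uniform for bounded $\kappa$. They remain valid if $A$ has an infrared cutoff not exceeding $w^2$.

We realize $\mathcal F$ as the $L^2$ space of a Gaussian measure, with expectation $\mathbb E_A$. In this space the transverse field $\varphi(f)=(a(f)+a^*(f))/\sqrt2$, for real $f$, acts by multiplication, and $A=\sqrt{4\pi}\,|p|^{-1/2}\mathbf 1_{|p|\le\kappa}\,\varphi$. We call a state $\Psi$ *dominated* if for all real $f$ and almost all $x$,
$$\langle\Psi(x),e^{\varphi(f)}\Psi(x)\rangle\le e^{\|f\|^2/4}\|\Psi(x)\|^2 .$$
By (A1) and (A2), there are minimizing sequences of dominated states.

Choose a real $\vartheta\in C_0^\infty(-1,1)$ with $\sum_j\vartheta(t-j)^2=1$. For integers $2\le j\le\kappa/w-1$ put
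$$\vartheta_j(k)=\vartheta(|k|/w-j),\qquad\varphi_j=\vartheta_j(p)\varphi,\qquad\omega_j=w(j-1).$$
Let $q_j(z)$ be the mean value of $|\varphi_j|^2$ over the ball of radius $r=w^{-2}$ about $z$, and let $|B_r|$ be the volume of this ball. Define
$$n_j=2\int\vartheta_j^2\frac{dk}{(2\pi)^3}-\frac2{|B_r|},\qquad u(z)=\sum_j\frac{4\pi q_j(z)}{w(j+1)},\qquad\mathcal V(z)=\sum_j\omega_j\frac{(n_j-2q_j(z))^2}{8q_j(z)} .$$
Thus $u$ is essentially a local average of $A^2$, and $\mathcal V\ge0$ is the local cost of squeezing.

The next lemma uses a Hardy inequality in field space, a device also used in [F1]. We apply it to thin momentum shells, which keeps the zero-point energy exact to leading order.

**Lemma 1.** *For every bounded measurable $D\subset\mathbb R^3$ and every $t\ge0$,*
$$H_f\ge\int_D\mathcal V(z)\,dz-Cw^5|D|,\qquad\mathcal V(z)+t\,u(z)\ge F_\kappa(t)-Cwt .$$

*Proof.* On transverse fields let $K=K_{j,z}=\vartheta_j(p)\mathbf 1_{|x-z|\le r}\vartheta_j(p)$. Then $0\le K\le1$ and $\operatorname{tr}K=n_j|B_r|+2\ge cw^{-3}$. In a real eigenbasis of $K$, with eigenvalues $\lambda_i$ and field coordinates $y_i$,
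$$d\Gamma(K)=\tfrac12\sum_i\lambda_i(-\partial_i^2+y_i^2-1),\qquad q:=\sum_i\lambda_iy_i^2=|B_r|\,q_j(z).$$
Expand $\sum_i\lambda_i\|(\partial_i+sy_i/q)\Psi\|^2\ge0$ with $s=(\operatorname{tr}K-2)/2$, and use $\lambda_i^2\le\lambda_i$. This gives $-\sum\lambda_i\partial_i^2\ge s^2/q$, and hence
$$\frac{d\Gamma(K_{j,z})}{|B_r|}\ge\frac{(n_j-2q_j(z))^2}{8q_j(z)}-\frac1{|B_r|}.$$
(Argue first with finitely many modes, then use Fatou's lemma.) Since
$$\sum_j\frac{\omega_j}{|B_r|}\int K_{j,z}\,dz=\sum_j\omega_j\vartheta_j^2\le|k|,$$
the first inequality follows.

Minimizing over each $q_j$ gives
$$\mathcal V+tu\ge\sum_j\frac{n_j}2\Big(\sqrt{\omega_j^2+8\pi t\tfrac{j-1}{j+1}}-\omega_j\Big).$$
The function $\sqrt{\omega^2+s}-\omega$ is decreasing in $\omega$, concave in $s$, and at most $s/2\omega$. On the support of $\vartheta_j$ we have $\omega_j\le|k|$ and $\frac{j-1}{j+1}\ge1-2w/|k|$. Moreover $n_j\ge2(1-w)(2\pi)^{-3}\int\vartheta_j^2$, and $\sum_j\vartheta_j^2=1$ for $2w\le|k|\le\kappa-2w$. The sum is therefore at least $F_\kappa(t)-Cwt$. ∎

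Let $D_z$ be the ball of radius $\ell w^{-1/2}$ about $z$.

**Lemma 2.** *For each $z$ there is a set $\mathcal G_z$ of field configurations with the following properties. If $\Psi$ is dominated, then $\|\mathbf 1_{\mathcal G_z^c}\Psi(x)\|^2\le w\|\Psi(x)\|^2$. For configurations in $\mathcal G_z$ and $\psi\in H_0^1(D_z)$,*
$$\|(\ell p+A)\psi\|^2\ge(1-Cw)\int\big(\ell^2|\nabla|\psi||^2+u|\psi|^2\big)-Cw\|\psi\|^2 . \tag{3.3}$$

*Proof.* Split $A=A_<+A_>$ at $|k|=w^2$. Write $A_>=\operatorname{curl}\Sigma$, where $\Sigma=p^{-2}\operatorname{curl}A_>$. Let $\mathcal G_z$ be the set on which each of the fields $w^{-2}A_<$, $A_>$, $\Sigma$, $\varphi_j$ is bounded at every point $y$ by $w^{-1}(1+|y-z|/\ell^2)$.

These fields and their first derivatives have vacuum variance at most $C\log\ell$. By domination and the Sobolev inequality, their suprema over a unit cube have $n$-th moments at most $C_n(\log\ell)^{n/2}$. Summing over cubes and fields, we find that $\mathcal G_z^c$ has probability at most $C_nw^{-1}\ell^6(w^2\log\ell)^{n/2}$. This is at most $w$ for a large fixed $n$.

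Now fix a configuration in $\mathcal G_z$. On $D_z$ we have $|A_<|\le2w$. Integration by parts gives
$$|\langle\psi,A_>\cdot p\,\psi\rangle|=\Big|\int\Sigma\cdot\operatorname{Im}(\nabla\bar\psi\wedge\nabla\psi)\Big|\le2w^{-1}\|\nabla\psi\|^2 .$$
With $f=|\psi|$ it follows that
$$\|(\ell p+A)\psi\|^2\ge(1-Cw)\big(\ell^2\|\nabla f\|^2+\|fA_>\|^2\big)-Cw\|f\|^2 .$$

It remains to compare $A_>^2$ with $u$. We have $\varphi_j=\tilde\vartheta_j(p)A_>$, where $\tilde\vartheta_j=\vartheta_j\sqrt{|k|/4\pi}$ and $\sum_j\frac{4\pi}{w(j+1)}\tilde\vartheta_j^2\le1$. The first two absolute moments of the kernel of $\tilde\vartheta_j(p)$ are bounded by $w^{-C}$, with an absolute exponent $C$. Hence
$$\|f\varphi_j-\tilde\vartheta_j(p)(fA_>)\|\le w^{-C}\|\nabla f\|.$$
Averaging $f^2$ over balls of radius $r$ changes it by at most $2r\|f\|\|\nabla f\|$ in $L^1$. Therefore
$$\int uf^2\le(1+w)\|fA_>\|^2+w^{-C}\|\nabla f\|\big(\|\nabla f\|+\|f\|\big).$$
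Choosing $n_0$ so large that $w^{-C}\le w\ell$ proves (3.3). ∎

*The lower bound.* Let $\chi_z$ be the translates of a smooth real function, with $\chi_z$ supported in $D_z$, $\int\chi_z^2dz=1$ and $\int\ell^2|\nabla\chi_z|^2dz\le Cw$. Let $\|\Phi\|\le1$ and $\frac12\le\gamma\le1$. The IMS formula and Lemma 1 give
$$\|(\ell p+A)\Phi\|^2+\frac\gamma{\ell^3}\langle\Phi,H_f\Phi\rangle\ge\int dz\,\mathbb E_A\Big[\|(\ell p+A)\psi\|^2+\frac\gamma{\ell^3}\|\psi\|^2\int_{D_z}\mathcal V\Big]-Cw, \tag{3.4}$$
where $\psi=\chi_z\Phi(\cdot,A)$.

Put $\phi(y)=\ell^{3/2}|\psi(\ell y)|/\|\psi\|$. On $\mathcal G_z$, apply (3.3) and then Lemma 1 pointwise with $t=\phi^2/\gamma$. The bracket in (3.4), divided by $\|\psi\|^2$, is at least
$$(1-Cw)\Big(\|\nabla\phi\|^2+\gamma\int F_\kappa(\phi^2/\gamma)\Big)-Cw . \tag{3.5}$$
Off $\mathcal G_z$ it is at least $\|\nabla\phi\|^2$, by the diamagnetic inequality. If $\Phi$ is dominated, these configurations have total weight at most $w$. With $\gamma=1$ we conclude that $\inf\operatorname{spec}\tilde T\ge e(\kappa)-Cw$.

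*The upper bound.* We use the product states of [LL, BH]. Let the particle be in the state $\ell^{-3/2}\phi(x/\ell)$, where $\phi\in C_0^\infty$ is real and normalized. The term $A\cdot p$ then has zero expectation. Leave the modes $|k|<s$ in the vacuum, at a cost $s^2/\pi$. Put the others in the ground state of the quadratic Hamiltonian $H_f+\int\phi_\ell^2A^2$, where $\phi_\ell=\phi(\cdot/\ell)$.

Let $\Pi$ project onto the transverse fields with $s\le|k|\le\kappa$. The energy of this ground state is
$$\tfrac12\operatorname{tr}\Big(\sqrt{p^2+8\pi\Pi\phi_\ell^2\Pi}-|p|\Big)=\frac1{2\pi}\int_0^\infty\operatorname{tr}\log\Big(1+8\pi\phi_\ell\frac\Pi{p^2+k_0^2}\phi_\ell\Big)dk_0 .$$
Writing the trace in momentum space and using dominated convergence, we find for each $n\ge1$
$$\ell^{-3}\operatorname{tr}\Big(\phi_\ell\frac\Pi{p^2+k_0^2}\phi_\ell\Big)^n\to2\int\phi^{2n}dx\int_{s\le|k|\le\kappa}\frac{dk}{(2\pi)^3(k^2+k_0^2)^n}.$$
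Approximate $t^{-1}\log(1+t)$ uniformly by polynomials, and use the case $n=1$ as a majorant in $k_0$. This shows that
$$\limsup_{\ell\to\infty}\,\inf\operatorname{spec}\tilde T\le\|\nabla\phi\|^2+\int F_\kappa(\phi^2)+s^2/\pi .$$
Letting $s\to0$ and optimizing over $\phi$ proves the convergence.

Finally, $\Xi\ge0$ by spreading $\phi$, so $\Xi=0$ for $\kappa\le\kappa_c$. Since $G(t)\le Ct^{11/6}$, we have $\int G(\phi^2)\le C\|\nabla\phi\|^{5/2}$. Thus $\|\nabla\phi\|$ stays away from zero along a minimizing sequence for $\kappa_c$. Inserting this sequence into the definition of $\Xi$ gives the last assertion. Theorem 1 is proved. ∎

The same argument supplies the starting point for the next section. We return to the original units, and write $A_\sigma$ for the part of $A$ with $|k|\ge\sigma$.

**Lemma 3.** *Let $\bar\kappa<\kappa_c$. There are $c\in(0,\frac18]$, $\eta\in(0,1]$ and $\gamma\in[\frac12,1)$ such that*
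$$(p+\sqrt\alpha A_\sigma)^2+\gamma H_f-U\ge\alpha\Lambda^2/\pi-\alpha^{-4+\eta}$$
*whenever $\Lambda\le\bar\kappa\alpha^{-5/2}$, $\sigma\le\log(1/\alpha)$, $U\ge0$ and $\|U\|_K\le c$.*

*Proof.* Choose $c$ and $\gamma$ with $(1-2c)\gamma\ge(\bar\kappa/\kappa_c)^{2/3}$. By (A1) and (A2), it suffices to consider dominated states. The potential lowers the normalized bracket in (3.4) by at most $c\|\nabla\phi\|^2$, so the bracket stays nonnegative off $\mathcal G_z$. Since $\gamma G(t/\gamma)\le G(t)/\gamma$, (3.2) gives
$$(1-2c)\|\nabla\phi\|^2+\gamma\int F_\kappa(\phi^2/\gamma)\ge\kappa^2/\pi .$$
By (3.5), the rescaled operator is bounded below by $\kappa^2/\pi-Cw$. This suffices, because $w$ is a positive power of $\alpha$. ∎

## 4. Proof of Theorem 2.

With $\eta$ and $\gamma$ from Lemma 3, put
$$L=\sigma=\log\frac1\alpha,\qquad\delta=\alpha^{-4+\eta},\qquad\epsilon=\alpha^{\eta/10},\qquad R=\alpha^{-3}.$$
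Until Section 4.4 we work on the Fock space over $|k|\ge\sigma$, and we give the photons a variable gap $\mu$:
$$T^\mu=(p+\sqrt\alpha A_\sigma)^2+d\Gamma(\omega),\qquad\omega=|k|-\sigma+\mu,\qquad\gamma\sigma\le\mu\le\alpha^{-4}.$$
The physical value is $\mu=\sigma$. Let $E^\mu=\inf\operatorname{spec}T^\mu$. We consider the following statement.

**Condition $S(\lambda,c)$.** *For all such $\mu$, and all $U\ge0$ with $\|U\|_K\le c$, we have $T^\mu-U\ge E^\mu-\lambda$.*

Since $\omega\ge\gamma|k|$ and $E^\mu\le\alpha\Lambda^2/\pi$, Lemma 3 gives $S(\delta,c)$. Our aim is $S(1,c')$. In Sections 4.1–4.3 we assume $S(\lambda,c)$ with $1\le\lambda\le\delta$ and with $c\le\frac18$ independent of $\alpha$. Constants may depend on $c$.

### 4.1. The interaction between past and future

Let $B$ be a ball of radius $R$, and let $U_0\ge0$ with $\|U_0\|_K\le c/2$. Let $\mathsf H$ be $T^\mu-U_0$ with Dirichlet conditions on $B$, and let $\mathcal E=\mathcal E(\mu)=\inf\operatorname{spec}\mathsf H$. The IMS formula gives $\mathcal E\le E^\mu+CR^{-2}$.

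For $0\le f\in L^2(B)$, formula (A.1) reads
$$\Psi_\tau(z):=\big(e^{-\tau(\mathsf H-\mathcal E)}f\Omega\big)(z)=\mathbb E^z\big[m(x)\,e^{a^*(\xi(x))}\Omega\big],\qquad m(x)\ge0 .$$
For two independent paths $x,y$ starting at $z$, define
$$X=\langle\xi(y),\xi(x)\rangle\in\mathbb R,\qquad d\nu=m(x)\,m(y)\,e^X\,\mathbb P^z(dx)\,\mathbb P^z(dy)\,dz .$$
One may think of $y$ as the past and of $x$ as the future. The measure $\nu$ is positive and symmetric in $x$ and $y$, and
$$\|\Psi_\tau\|^2=\int d\nu,\qquad\langle\Psi_\tau,N\Psi_\tau\rangle=\int X\,d\nu . \tag{4.1}$$

**Lemma 4.** *Let $\tau\ge\alpha^{10}$, and suppose that $\|\Psi_{\tau-t}\|\le Me^{t/4}$ for $0\le t\le\tau$. Then*
$$\int|X|\,d\nu\le\epsilon\,(1+\lambda/\mu)\,M^2 .$$

*Proof.* We call a set *negligible* if its $\nu$-measure is at most $C_n\alpha^nM^2$ for every $n$.

For $U\ge0$ put $\mathcal B(U)=\mathcal E-\inf\operatorname{spec}(\mathsf H-U)$. This function is convex, and $0\le\mathcal B(U)\le\|U\|_\infty$. By $S(\lambda,c)$,
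$$\mathcal B(U)\le2\lambda\qquad\text{if }\ \|U\mathbf 1_B\|_K\le c/2 . \tag{4.2}$$
The part of $\sqrt\delta/|x-z|$ inside the radius $c/(2\sqrt\delta)$ has Kato norm $c/2$, and the remainder is bounded by $2\delta/c$. Hence, by convexity,
$$\mathcal B(\varrho*|x|^{-1})\le C\sqrt\delta\,\|\varrho\|_1\qquad\text{if }\ \varrho\ge0,\ \ \|\varrho\|_1\le\sqrt\delta . \tag{4.3}$$

*Step 1. An exponential estimate.* Let $b_t$ and $U_t\ge0$ be as in (A3), with $|b_t|+U_t\le\alpha^{-C}e^{-t/2}$. We claim that $\Phi=\mathcal U(0,\tau)f\Omega$ satisfies
$$\sup_z\|\Phi(z)\|\le\alpha^{-C'}M\exp\int_0^\tau\mathcal B(U_t)\,dt, \tag{4.4}$$
where $C'$ depends on $C$.

Divide $[0,\tau]$ into equal intervals $[t_j,t_{j+1}]$, $j\ge0$, of length between $\alpha^n$ and $2\alpha^n$, with $n$ large depending on $C$. Let
$$D_j=\mathcal U(t_j,t_{j+1})-e^{-(t_{j+1}-t_j)(\mathsf H-\mathcal E)}.$$
On such short intervals we estimate (A.1) directly. We use Hölder's inequality, the bound $\mathcal E\le C\alpha^{-4}$, and Khasminskii's bound $\mathbb E^z\exp(4\int U_0)\le2$. This gives
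$$\|D_j\|\le\alpha^{-C'}e^{-t_j/2},\qquad\|\mathcal U(0,t_1)\|_{L^2\to L^\infty}\le\alpha^{-C'}.$$
Now (4.4) follows from (A3), the hypothesis on $M$, and the identity
$$\mathcal U(t_1,\tau)f\Omega=\Psi_{\tau-t_1}+\sum_{j\ge1}\mathcal U(t_1,t_j)\,D_j\,\Psi_{\tau-t_{j+1}} .$$
Taking the scalar product of $\Phi$ with $\Psi_\tau$, we also obtain
$$\int\exp\Big(\int_0^\tau b_t(y_t)\cdot dy_t+\int_0^\tau(U_t-|b_t|^2)(y_t)\,dt\Big)d\nu\le\alpha^{-C'}M^2\exp\int_0^\tau\mathcal B(U_t)\,dt . \tag{4.5}$$

*Step 2. Crude bounds.* For each $k$, the real and imaginary parts of the components of $\xi(y)(k)$ have the form $\int b_t\cdot dy_t$ with $|b_t|\le e^{-t}$. Applying (4.5) with $\pm b_t$ and $U_t=|b_t|^2$ gives
$$\int\|\xi(y)\|^n\,d\nu\le C_n\alpha^{-C}\Lambda^{3n/2}M^2\qquad(n\ge2).$$
Hence $\{\|\xi(y)\|>\alpha^{-4}\}$ is negligible, and $\int X^2d\nu\le\alpha^{-C}M^2$.

For fixed $y$ we can write $X=\int_0^\tau b^y_s(x_s)\cdot dx_s$, where
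$$b^y_s(z)=i\sqrt\alpha\,\langle\xi(y),e^{-s\omega}g_z\rangle=\alpha\int_0^\tau W_{s+t}(z-y_t)\,dy_t,$$
$$W_t(x)=\int_{\sigma\le|k|\le\Lambda}\frac{(1-\hat k\otimes\hat k)\,e^{ikx-t\omega}}{4\pi^2|k|}\,dk .$$
The field $b^y_s$ is real and divergence free. If $\|\xi(y)\|\le\alpha^{-4}$, then $b^y_s(z)$ and its first derivatives in $s$ and $z$ are bounded by $\alpha^{-C}e^{-\mu s}$. In particular, for a suitable constant $C_1$,
$$|b_s^y|\le\alpha e^{-s/2}\qquad\text{for }\ s\ge s_1:=C_1L/\mu . \tag{4.6}$$

*Step 3. The field generated by the past has small Kato norm.* Put
$$Q_s(z)=\alpha^2\int_0^\tau|W_{s+t}(z-y_t)|^2dt,$$
with the Hilbert–Schmidt norm of the matrix. Fix $s\le s_1$ and $z\in\bar B$, and let $Y$ be a component of $b_s^y(z)$. By (4.5) with $U_t=0$,
$$\int e^{\zeta Y-\zeta^2Q_s(z)}d\nu\le\alpha^{-C}M^2\qquad\text{for real }\zeta\text{ with }|\zeta|\le\alpha^{-11}.$$
Outside a set of measure $\alpha^{-C}e^{-L^2}M^2$, we therefore have $|Y|\le\zeta Q_s(z)+L^2/\zeta$ for all dyadic $\zeta\in[\alpha^{11},\alpha^{-11}]$. Since $Q_s\le C\alpha^{-8}$, optimizing over $\zeta$ gives
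$$|b^y_s(z)|^2\le CL^2Q_s(z)+C\alpha^{20}. \tag{4.7}$$

Next, Plancherel's theorem gives $\|W_t\|_2^2\le C\min(\Lambda,1/t)e^{-2t}\le\delta$. Thus (4.3) applies to
$$U_t=\delta^{-1/2}\,|W_{s+t}|^2*|\cdot-z|^{-1},$$
and $\int_0^\tau\mathcal B(U_t)\,dt\le CL$. Use (4.5) with $b_t=0$. Outside another set of measure $\alpha^{-C}e^{-L^2}M^2$,
$$\int\frac{Q_s(z')}{|z'-z|}\,dz'=\alpha^2\sqrt\delta\int_0^\tau U_t(y_t)\,dt\le CL^2\alpha^2\sqrt\delta . \tag{4.8}$$

If $\|\xi(y)\|\le\alpha^{-4}$, all terms in (4.7) and (4.8) are Lipschitz in $(s,z)$, with constant $\alpha^{-C}$. We may therefore use a net of $\alpha^{-C}$ points in $[0,s_1]\times\bar B$. This gives a set $\mathcal P$ of paths $y$, with negligible complement, on which $\|\xi(y)\|\le\alpha^{-4}$ and (4.7), (4.8) hold for all such $(s,z)$. The Newton potential of a nonnegative function supported in $\bar B$ attains its maximum in $\bar B$. Consequently
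$$\big\||b_s^y|^2\mathbf 1_B\big\|_K\le CL^4\alpha^2\sqrt\delta=CL^4\alpha^{\eta/2}\qquad(y\in\mathcal P,\ s\le s_1). \tag{4.9}$$

*Step 4. Integration over the future.* Let $\theta=\alpha^{-\eta/8}$ and $y\in\mathcal P$. Apply (4.4) with $b_s=(1\pm\theta)b_s^y$ and $U_s=|b_s|^2$. By (4.9), (4.2) and (4.6),
$$\int_0^\tau\mathcal B(U_s)\,ds\le2\lambda s_1+1 .$$
Therefore, for every $z$,
$$\int m(x)\,e^{(1\pm\theta)X}\,\mathbb P^z(dx)=\langle\Omega,\Phi(z)\rangle\le Me^{CL(1+\lambda/\mu)}.$$
Moreover, $\int\mathbb E^z[m(y)]\,dz=\int\langle\Omega,\Psi_\tau(z)\rangle\,dz\le|B|^{1/2}M$. Hence
$$\int_{y\in\mathcal P}e^{\theta|X|}\,d\nu\le M^2e^{CL(1+\lambda/\mu)}.$$
It follows that $|X|\le\theta^{-1}L^2(1+\lambda/\mu)$ outside a negligible set. On that set we use the Schwarz inequality and Step 2. Since $\theta^{-1}L^2\le\epsilon/2$, the lemma follows. ∎

Take $f=\mathbf 1_B$. By (A1), the states $\Psi_\tau/\|\Psi_\tau\|$ minimize $\mathsf H$ as $\tau\to\infty$, and the convex function $\log\|\Psi_\tau\|$ is $o(\tau)$. The hypothesis of Lemma 4 therefore holds for large $\tau$ with $M=\|\Psi_\tau\|$. By (4.1),
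$$\mathsf H\ \text{ has a normalized minimizing sequence with }\ \langle N\rangle\le\epsilon(1+\lambda/\mu). \tag{4.10}$$
Using this sequence as trial states for $\mu'\ge\mu$, we get
$$\mathcal E(\mu')\le\mathcal E(\mu)+\epsilon\,(\mu'-\mu)(1+\lambda/\mu). \tag{4.11}$$

### 4.2. The vacuum amplitude

Let $\mu\ge\lambda$, $h=T^\mu-E^\mu$, and
$$Z_\tau(P)=\langle\Omega,e^{-\tau(T^\mu_P-E^\mu)}\Omega\rangle=\mathbb E^0\big[e^{\tau E^\mu-S_\tau}e^{iPx_\tau}\big].$$
Then $0\le Z_\tau(P)\le Z_\tau(0)\le1$. Since $0\le1-e^{-\tau h}\le\min(1,\tau h)$, the vacuum component $\psi$ of any state $\Psi$ satisfies
$$\langle\psi,(1-Z_\tau(p))\psi\rangle\le2\langle\Psi,(\tau h+N)\Psi\rangle . \tag{4.12}$$

**Lemma 5.** *Uniformly in $\mu\ge\lambda$, $0<\tau\le1$ and $P\in\mathbb R^3$,*
$$Z_\tau(P)=e^{-\tau P^2}+o(1),\qquad1-Z_\tau(P)\ge c_0\min(\tau P^2,1),$$
*with a constant $c_0>0$.*

*Proof.* From (4.12), and (4.10) with $U_0=0$, we obtain $Z_\tau(0)\ge1-C\epsilon$. Since $S_\tau\ge0$ and $\mathbb ES_\tau\le C\tau\alpha^{-4}$, we also have
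$$|Z_\tau(P)-e^{-\tau P^2}|\le\epsilon\qquad(\tau\le2\alpha^{10}). \tag{4.13}$$
We claim that
$$|Z_{2\tau}(P)-Z_\tau(P)^2|\le C\epsilon\qquad(\tau\le1). \tag{4.14}$$

By (4.13), we may assume that $\tau\ge\alpha^{10}$. The difference in (4.14) is the squared norm of the non-vacuum part of $e^{-\tau(T^\mu_P-E^\mu)}\Omega$. It is therefore at most the expectation of $N$ in this vector. That expectation is at most $\int|X|\,d\nu^0$, where
$$d\nu^0=e^{2\tau E^\mu-S_\tau(x)-S_\tau(y)+X}\,\mathbb P^0(dx)\,\mathbb P^0(dy).$$
Apply Lemma 4 with $U_0=0$, $f=\mathbf 1_B$ and $M^2=|B|$, and keep only the starting points within $R/2$ of the centre. By translation invariance, the pairs of paths that stay within $R/2$ of the origin contribute at most $16\epsilon$ to $\int|X|\,d\nu^0$. The density of $\nu^0$ is at most $e^{2E^\mu}$. The remaining pairs therefore contribute at most $\alpha^{-C}\exp(C\alpha^{-4}-R^2/C)\le\epsilon$. This proves (4.14).

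The function $Z_\tau$ is the Fourier transform of a positive, rotation invariant measure. For real $\zeta$ we have $\operatorname{Re}T^\mu_{i\zeta}=T^\mu_0-\zeta^2$, so $Z_\tau(i\zeta)\le e^{\tau\zeta^2}$. The fourth moment of the measure is thus $O(\tau^2)$, and
$$Z_\tau(P)=Z_\tau(0)-d_\tau\,\tau P^2+O(\tau^2|P|^4),\qquad0\le d_\tau\le C. \tag{4.15}$$
Choose $\tau P^2=\sqrt\epsilon$. Then (4.13) gives $d_\tau=1+O(\sqrt\epsilon)$ for $\tau\le2\alpha^{10}$, and (4.14) gives $|d_{2\tau}-d_\tau|\le C\sqrt\epsilon$ for $\tau\le\frac12$. Hence $d_\tau=1+O(L\sqrt\epsilon)$ for all $\tau\le1$.

By (4.14), $Z_\tau=(Z_{\tau/n})^n+O(n\epsilon)$ for $n=2^j$. Insert (4.15), let $\alpha\to0$, and then let $n\to\infty$. This proves the first assertion for bounded $\tau P^2$. It extends to all $P$, because $Z_\tau(P)$ decreases in $\tau$. The second assertion follows from (4.15) when $\tau P^2$ is small, and from the first assertion otherwise. ∎

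### 4.3. The induction

**Lemma 6.** *$S(\lambda,c)$ implies $S(\max(1,\sqrt\epsilon\,\lambda),c')$, with $c'>0$ independent of $\alpha$.*

*Proof.* First let $\mu\ge\lambda$. By (4.12) and Lemma 5 with $\tau=1/\lambda$,
$$\min(P_{tot}^2,\lambda)\le C(h+\lambda N).$$
Let $U\ge0$ with $\|U\|_K\le1$. Split a state into its parts with $P_{tot}^2\le\lambda$ and $P_{tot}^2>\lambda$. This splitting commutes with $h$. On the first part use $U\le P_{tot}^2$. On the second use $U\le c^{-1}(h+\lambda)$, which is $S(\lambda,c)$. We obtain
$$U\le C\big(h+\min(P_{tot}^2,\lambda)\big)\le C_2(h+\lambda N).$$
Put $c'=\min(c/2,1/C_2)$ and let $\|U_0\|_K\le c'$. Then $h-U_0\ge-\lambda N$. Evaluating this on the sequence in (4.10) gives
$$\mathcal E(\mu)\ge E^\mu-2\epsilon\lambda .$$

If $\mu<\lambda$, we pass from $\mu$ to $\lambda$ in at most $CL$ steps, each of which at most doubles the gap. By (4.11),
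$$\mathcal E(\mu)\ge\mathcal E(\lambda)-CL\epsilon\lambda\ge E^\lambda-CL\epsilon\lambda\ge E^\mu-CL\epsilon\lambda .$$
These bounds hold for every position of the ball $B$. The IMS formula removes the Dirichlet condition at a cost $CR^{-2}$. ∎

After at most $80/\eta$ applications of Lemma 6, we arrive at $S(1,c)$ with a new constant $c>0$. Now (4.11), with $U_0=0$, gives $E^\sigma-E^{\gamma\sigma}=o(1)$. Since $T^\sigma=T^{\gamma\sigma}+(1-\gamma)\sigma N$, it follows that
$$T^\sigma-E^\sigma\ge(1-\gamma)\sigma N-o(1).$$
Let $P_\Omega$ be the vacuum projection. Because $\sigma\to\infty$, we have $\|(1-P_\Omega)e^{-(T^\sigma-E^\sigma)}\|\to0$. Together with Lemma 5, this gives
$$\big\|e^{-(T^\sigma-E^\sigma)}-e^{-p^2}\otimes P_\Omega\big\|\to0 . \tag{4.16}$$

### 4.4. Soft photons and the end of the proof

On the full Fock space let $v_s=p+\sqrt\alpha A_s$, and let $h_s$ be $v_s^2+H_f$ minus the bottom of its spectrum. Thus $h_0=T-E_0$.

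For $0\le s'<s\le L$ put $\mathsf a=\sqrt\alpha(A_{s'}-A_s)$. The operator $h_s$ dominates the energy of the photons with $|k|<s$, so $\mathsf a^2\le C\alpha s(h_s+s)$. Apply (A1) for each fixed configuration of these modes. It gives
$$h_s+2t\,\mathsf a\cdot v_s+t^2\mathsf a^2\ge0\qquad(t\in\mathbb R).$$
The same holds with a constant unit vector $\mathbf e$ in place of $\mathsf a$. Hence
$$\pm\mathsf a\cdot v_s\le C\sqrt{\alpha s}\,(h_s+s),\qquad\pm\mathbf e\cdot v_s\le s^{-1/2}(h_s+s). \tag{4.17}$$
In particular, the two self-energies differ by at most $Cs\sqrt{\alpha s}$, and
$$\pm(h_{s'}-h_s)\le C\sqrt{\alpha s}\,(h_s+s). \tag{4.18}$$

*Proof of i).* Adding the free photons with $|k|<\sigma$ to (4.16) shows that $h_\sigma\to p^2+H_f$ in the norm resolvent sense. By (4.18), the same is true for $h_0$ and $h_1$.

*Proof of ii).* The bottom of the fibre of $p^2+H_f$ is $P^2$ for $|P|\le1/2$. Thus i) proves the claim when $P$ is bounded away from zero.

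For small $P$, put $s_j=2^{-j}$ and let $\mathcal F_j$ be the Fock space over $|k|\ge s_j$. Let $\hat h_j(P)$ be the fibre of $h_{s_j}$ restricted to $\mathcal F_j$, and let $\hat e_j(P)$ be the bottom of its spectrum. Then $\hat e_j(0)=0$.

We claim that the second min-max value of $\hat h_j(0)$ is at least $s_j/2$. For $j=0$ this follows from the convergence of $h_1$. Suppose it holds for $j$. It then holds for the same operator on $\mathcal F_{j+1}$, because an additional free photon costs at least $s_{j+1}=s_j/2$. Now (4.18) gives the claim for $j+1$.

On $\mathcal F_{j+1}$, consider the zero-momentum fibre of $h_{s_j}$ with $v_{s_j}$ replaced by
$$v_{s_j}+\zeta\mathbf e+z\sqrt\alpha\,(A_{s_{j+1}}-A_{s_j}).$$
Let $\rho>0$ be a small constant. By (4.17) and analytic perturbation theory, the lowest eigenvalue extends to an analytic function $\mathsf e(\zeta,z)$ on
$$|\zeta|\le\rho\sqrt{s_j},\qquad|z|\le\rho/\sqrt{\alpha s_j},$$
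with $|\mathsf e|\le s_j$. It is even in $\zeta$, by rotation invariance. The Schwarz lemma gives, for real $\zeta$ in this range,
$$|\hat e_{j+1}(\zeta\mathbf e)-\hat e_j(\zeta\mathbf e)|=|\mathsf e(\zeta,1)-\mathsf e(0,1)-\mathsf e(\zeta,0)+\mathsf e(0,0)|\le C\sqrt{\alpha s_j}\,\zeta^2 .$$
For $j=0$, the convergence of $h_1$ and Vitali's theorem give $\mathsf e(\zeta,0)/\zeta^2\to1$ uniformly on $|\zeta|\le\rho/2$. Summing over the scales, we find
$$\hat e_j(Q)=(1+o(1))\,Q^2\qquad\text{for }\ |Q|\le\rho\sqrt{s_j}/2,$$
uniformly in $j$.

Given $0<|P|\le\rho/4$, choose $j$ with $\rho\sqrt{s_{j+1}}<4|P|\le\rho\sqrt{s_j}$. The bottom of the full fibre of $h_{s_j}$ at $P$ lies between $\inf_k\big(\hat e_j(P-k)+|k|\big)$ and $\hat e_j(P)$. Both equal $(1+o(1))P^2$, as one sees by treating $|k|\le|P|$ and $|k|>|P|$ separately. Since $s_j\le CP^2$, (4.18) with $s'=0$ proves ii).

*Proof of iii).* By $S(1,c)$ and (4.18),
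$$U\le C\|U\|_K(h_0+1)\qquad\text{for all }U\ge0 .$$
The potential $V$ is the sum of a bounded function and a function whose modulus has arbitrarily small Kato norm. Together with i), this gives
$$\inf\operatorname{spec}(th_0+V)\to\inf\operatorname{spec}(tp^2+V)\qquad(t>0). \tag{4.19}$$
In particular $\Delta_E\to e_0$, and $\limsup\beta_1\le\beta_0$.

Now let $V=\beta V_0$ with $\beta<\beta_0$. Choose $0<t<1$ with $(1-t)p^2+V-t|V|\ge0$. Split $\Psi=\Psi_<+\Psi_>$ at $|P_{tot}|=\rho'$. Then
$$\langle\Psi,(h_0+V)\Psi\rangle\ge\big\langle\Psi_<,\big(h_0-(1+t^{-1})|V|\big)\Psi_<\big\rangle+\big\langle\Psi_>,(h_0+V-t|V|)\Psi_>\big\rangle .$$
The operator $|p|^{-1}|V||p|^{-1}$ is compact, and $h_0\ge P_{tot}^2/2$ on the first subspace by ii). Hence the first term is nonnegative for a small $\rho'$ independent of $\alpha$. By (4.19) and i), the second term is at least $(t\rho'^2-o(1))\|\Psi_>\|^2$. Thus $\Delta_E=0$ for small $\alpha$, and $\liminf\beta_1\ge\beta_0$. Theorem 2 is proved. ∎

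## 5. Proof of Theorem 3.

We construct a coordinate $Y$ which stays close to the particle but depends almost only on the field. Boosting or localizing in $Y$ then costs little energy. Reading the position off the photon cloud is also the strategy of [F2], in the regime of fixed $\alpha$.

We use the units and notation of Section 3. Put $3\gamma_1=\kappa^2\Xi(\kappa)>0$ and
$$\Theta(z)=\big(\kappa^2/\pi-\gamma_1-u(z)\big)_+ .$$
This function measures the local suppression of $A^2$. Since $F_\kappa'(0)=\kappa^2/\pi$, Lemma 1 with a small fixed $t$ gives $\Theta\le C\mathcal V$.

Let $\Psi$ be a normalized dominated state with energy at most $\inf\operatorname{spec}\tilde T+1/\ell$, and write $\langle\cdot\rangle$ for expectations in $\Psi$. All bounds below are uniform in $\Psi$. Fix an integer $n$. By Lemma 1, for large $\ell$,
$$\Big\langle\ell^{-3}\int_{|z-x|\le2^{n+1}\ell}\Theta(z)\,dz\Big\rangle\le C,$$
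with $C$ independent of $n$. Hence there is $\rho\in\{2\ell,4\ell,\dots,2^n\ell\}$ such that
$$\langle J\rangle\le C/n,\qquad J=\ell^{-3}\int_{\rho\le|z-x|\le2\rho}\Theta(z)\,dz .$$

Let $0\le\chi\le1$ equal one on $|y|\le\rho$, vanish on $|y|\ge2\rho$, and satisfy $|\nabla\chi|\le C/\rho$. With a small constant $c_1>0$, define
$$I=\ell^{-3}\int\chi^2(z-x)\Theta(z)\,dz,\qquad Y=x+\frac{\ell^{-3}\int(z-x)\,\chi^2(z-x)\,\Theta(z)\,dz}{\max(I,c_1)} .$$
Then $|Y-x|\le2\rho$. The Schwarz inequality gives
$$\rho^2|\nabla_xI|^2\le CIJ,\qquad|\nabla_xY|^2\le C\big(\mathbf 1_{I\le c_1}+J\big). \tag{5.1}$$
The second bound holds because, where $I>c_1$, the derivative of $x$ cancels that of the factor $z-x$. Only terms containing $\nabla\chi$ remain.

In the Gaussian representation, $H_f$ is the Dirichlet form $\frac12\mathbb E_A\||k|^{1/2}\delta\Psi/\delta\varphi\|^2$. For real Lipschitz functions $\zeta_i(x,A)$ with $\sum\zeta_i^2=1$, the IMS formula therefore reads
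$$\sum_i\langle\zeta_i\Psi,\tilde T\zeta_i\Psi\rangle=\langle\tilde T\rangle+\sum_i\langle\mathcal D(\zeta_i)\rangle,\qquad\mathcal D(\zeta)=\ell^2|\nabla_x\zeta|^2+\frac1{2\ell^3}\Big\||k|^{1/2}\frac{\delta\zeta}{\delta\varphi}\Big\|^2 . \tag{5.2}$$
The function $u(z)$ is a nonnegative quadratic form in the modes $|k|\le\kappa$, of norm at most $C/(wr^3)\le C$. Hence $\|\delta\Theta(z)/\delta\varphi\|\le C$, and
$$\|\delta I/\delta\varphi\|\le C_n,\qquad\|\delta Y/\delta\varphi\|\le C_n\ell . \tag{5.3}$$

The next lemma says that the particle is almost always accompanied by a cloud.

**Lemma 7.** *If $c_1$ is small enough, independently of $n$, then $\langle\mathbf 1_{I\le c_1}\rangle\le C/n+o(1)$ as $\ell\to\infty$.*

*Proof.* Choose Lipschitz functions $\zeta_1(I)$, $\zeta_2(I)$ with $\zeta_1^2+\zeta_2^2=1$, such that $\zeta_1=1$ for $I\le c_1$ and $\zeta_1=0$ for $I\ge2c_1$. Put $\Phi=\zeta_1\Psi$. By (5.1)–(5.3) and Theorem 1,
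$$\langle\Phi,\tilde T\Phi\rangle\le(\kappa^2/\pi-3\gamma_1)\|\Phi\|^2+C/n+o(1).$$

For a lower bound, fix the field and tile $\mathbb R^3$ with cubes $Q$ of diameter $\ell$. If $Q$ meets the set $\{I\le2c_1\}$, then $\int_Q\Theta\le2c_1\ell^3$. Since $\Theta$ is bounded, the Hölder and Sobolev inequalities give
$$\int_Q\Theta f^2\le Cc_1^{2/3}\int_Q\big(\ell^2|\nabla f|^2+f^2\big).$$
Choose $c_1$ with $Cc_1^{2/3}\le\min(1,\gamma_1)$. Since $u\ge\kappa^2/\pi-\gamma_1-\Theta$, every $f$ supported in $\{I\le2c_1\}$ satisfies
$$\int\big(\ell^2|\nabla f|^2+uf^2\big)\ge(\kappa^2/\pi-2\gamma_1)\|f\|^2 .$$
Now (3.4), Lemma 2 and $|\Phi|\le|\Psi|$ give
$$\langle\Phi,\tilde T\Phi\rangle\ge(\kappa^2/\pi-2\gamma_1)\|\Phi\|^2-Cw .$$
Comparing the two bounds proves the lemma. ∎

By (5.1), (5.3) and Lemma 7,
$$\ell^{-2}\sum_{i=1}^3\langle\mathcal D(Y_i)\rangle\le d,\qquad d=C/n+o(1).$$
Return to the original units, in which $|Y-x|\le2^{n+1}\alpha^2$. Letting $n$ grow sufficiently slowly as $\alpha\to0$, we may assume that both $d$ and $\sup|Y-x|$ tend to zero.

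*Proof of i).* Apply (5.2) to $\cos(P\cdot Y)$ and $\sin(P\cdot Y)$. In the original units this gives
$$\tfrac12\sum_\pm\big\langle e^{\pm iPY}\Psi,\,Te^{\pm iPY}\Psi\big\rangle\le\langle T\rangle+dP^2 .$$
The coordinate $Y$ is covariant under joint translations of the particle and the field. Hence $e^{\pm iPY}$ shifts the total momentum by $\pm P$.

Take $\Psi$ proportional to $e^{-\tau T}f\Omega$, where $f$ is a Gaussian. Let the width of $f$ tend to infinity, and then let $\tau\to\infty$. The total momentum of $\Psi$ concentrates at zero, and $\langle T\rangle\to E_0$ by (A1). Since $E(\cdot)$ is continuous and even, we obtain $0\le E(P)-E_0\le dP^2$.

*Proof of ii).* Let $f\in C_0^\infty$ be real and normalized. Apply (5.2) to the continuous partition of unity $f(Y-z)$, $z\in\mathbb R^3$. Each operator $T+V(x-z)$ is unitarily equivalent to $H$, so
$$\inf\operatorname{spec}H\le\langle T\rangle+d\,\|\nabla f\|^2+\Big\langle\int f(z+Y-x)^2\,V(z)\,dz\Big\rangle .$$
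We may take $\langle T\rangle$ arbitrarily close to $E_0$. Hence $\liminf\Delta_E\ge-\int f^2V$ for every such $f$. The bound $\Delta_E\le-\operatorname{ess\,inf}V$ is trivial, so $\Delta_E\to-\operatorname{ess\,inf}V$. Applied to $V=\beta V_0$ for each $\beta>0$, this shows that $\beta_1\to0$. Theorem 3 is proved. ∎

## 6. Appendix.

We regard one-photon functions as transverse vector fields, and call them real if $f(-k)=\overline{f(k)}$. Then $A_\sigma(x)=a(g_x)+a^*(g_x)$, where the three components of $g_x$ are real and $\operatorname{div}_xg_x=0$.

Let $\omega$ be any of the dispersion relations used above, let $U_0\ge0$ with $\|U_0\|_K\le\frac18$, and let $B$ be a ball or $\mathbb R^3$. Let
$$\mathsf H=(p+\sqrt\alpha A_\sigma)^2+d\Gamma(\omega)-U_0$$
with Dirichlet conditions on $B$, and let $\mathcal E=\inf\operatorname{spec}\mathsf H$. We write $\mathbb P^z$ and $\mathbb E^z$ for the law and expectation of Brownian motion with generator $\Delta$, started at $z$.

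We use the Feynman–Kac formula of Hiroshima [H1], in the form given by Matte [M, Theorem 1.1 and the remarks and corollary following it]:
$$(e^{-t\mathsf H}\Psi)(z)=\mathbb E^z\Big[\mathbf 1_{\{x_{[0,t]}\subset B\}}\,e^{\int_0^tU_0(x_s)ds}\,\mathcal K_t\,\Psi(x_t)\Big],\qquad\mathcal K_t=e^{-S_t}e^{a^*(\xi)}e^{-t\,d\Gamma(\omega)}e^{a(\tilde\xi)} . \tag{A.1}$$
Here
$$\xi=i\sqrt\alpha\int_0^te^{-s\omega}g_{x_s}\cdot dx_s,\qquad\tilde\xi=-i\sqrt\alpha\int_0^te^{-(t-s)\omega}g_{x_s}\cdot dx_s,\qquad S_t=\frac\alpha2\Big\|\int_0^tj_sg_{x_s}\cdot dx_s\Big\|^2,$$
and the $j_s$ are isometries with $j_s^*j_{s'}=e^{-|s-s'|\omega}$. Thus $S_t\ge0$ and $\mathbb ES_t\le t\alpha\Lambda^2/\pi$.

The operator $\mathcal K_t$ is a contraction, and it is multiplicative under concatenation of paths. A real divergence-free classical vector potential $b$ adds the factor $e^{i\int b\cdot dx}$. For $B=\mathbb R^3$ and $U_0=0$, the fibre semigroups are $\mathbb E^0[\mathcal K_te^{i(P-P_f)x_t}]$; see [H3]. In Section 4.1, the weight is
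$$m(x)=\mathbf 1_{\{x_{[0,\tau]}\subset B\}}\,f(x_\tau)\exp\Big(\tau\mathcal E-S_\tau+\int_0^\tau U_0(x_s)\,ds\Big).$$

**(A1)** *Adding a real divergence-free classical vector potential does not lower $\mathcal E$. In the translation invariant case the fibre energy is minimal at $P=0$. If $f\in L^2(B)$ is strictly positive, then $\mathcal E$ is the bottom of the support of the spectral measure of $f\Omega$. The same holds for $\Omega$ in the fibre $P=0$.*

These are standard consequences of positivity [H2, H3]. The vectors $\xi$ and $\tilde\xi$ are purely imaginary, so $i^{-N}\mathcal K_ti^N$ preserves positivity in the Gaussian representation. Taking absolute values in that representation gives the first two statements. It also gives $\|e^{-t\mathsf H}\Psi\|\le\|e^{-t\mathsf H}f\Omega\|$ whenever $|i^{-N}\Psi|\le f$. Such vectors span a dense set, which proves the third statement. The argument in the fibre is the same.

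**(A2)** *For $f\ge0$, the state $e^{-\tau\mathsf H}f\Omega$ is dominated.*

This is a form of Gaussian domination; compare [H4]. For real $g$,
$$\big\langle e^{a^*(\xi')}\Omega,\,e^{\varphi(g)}e^{a^*(\xi)}\Omega\big\rangle=e^{\|g\|^2/4}\,e^{\langle\xi',\xi\rangle}\,e^{(\langle g,\xi\rangle+\langle\xi',g\rangle)/\sqrt2}.$$
If $\xi$ and $\xi'$ are purely imaginary, the second factor is positive and the third has modulus one. Integrating over two independent paths in (A.1) proves the claim.

**(A3)** *Let $b_t(x)$ and $U_t(x)$ be real, bounded and uniformly continuous, with $b_t$ smooth and divergence free in $x$. Define the propagator $\mathcal U(s,t)$ by inserting into (A.1), on the time interval $[s,t]$, the factor*
$$\exp\Big((t-s)\mathcal E+\int_s^tb_r(x_r)\cdot dx_r+\int_s^t(U_r-|b_r|^2)(x_r)\,dr\Big).$$
*Then*
$$\|\mathcal U(s,t)\|\le\exp\int_s^t\big(\mathcal E-\inf\operatorname{spec}(\mathsf H-U_r)\big)\,dr .$$

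First let $b$ and $U$ be independent of time. Both sides of (A.1) are entire in the coefficient of a bounded classical vector potential. Hence $\mathcal U$ is the semigroup of the sectorial form
$$(p+\sqrt\alpha A_\sigma-ib)^2+|b|^2+d\Gamma(\omega)-U_0-U-\mathcal E .$$
The real part of this form is $\mathsf H-U-\mathcal E$, which gives the bound. The Markov property extends it to coefficients that are piecewise constant in time. The general case follows by uniform approximation, under which the inserted factors converge in every $L^q(\mathbb P^z)$, uniformly in $z$.
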